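\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremL}{Theorem}
\renewcommand{\thetheoremL}{\Alph{theoremL}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\bT}{\mathbb T}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\ind}{ind}
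\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[2]{\medskip\noindent\emph{Step} #1 (\emph{#2}).}

\begin{document}

\title[The Conley--Zehnder Theorem and the Conley Conjecture]{The Conley--Zehnder Theorem and the Conley Conjecture in random dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Conley--Zehnder Theorem, and Hingston's solution of the Conley Conjecture, from the torus to stationary ergodic Hamiltonians on $\bR^{2d}$. We assume only that a rare local event cannot be forced from far away. This holds for periodic, finitely dependent and Gibbsian fields. Fixed points then have positive density, and if they are isolated, so do the periodic points of every large prime period. For finitely dependent fields the density of fixed points has a universal lower bound. We also prove the fixed point statement proposed by Pelayo and Rezakhanlou for stationary symplectic maps, under the same assumption or under logarithmic mixing, without an isotopy or a bound on derivatives.
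\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is about periodic points of symplectic maps of $\bR^{2d}$ that are random and stationary in space. Lifts of maps of the torus are the simplest examples (Appendix~B).

Arnol'd conjectured that the Poincar\'e--Birkhoff Theorem has a symplectic counterpart in every dimension. Conley and Zehnder \cite{CZ} confirmed this for the torus: a Hamiltonian map of $\bT^{2d}$ has at least $2d+1$ fixed points. Conley conjectured that it also has infinitely many periodic points. This was proved under a weak nondegeneracy assumption by Salamon and Zehnder \cite{SZ}, and in general by Hingston \cite{Hi}. For other closed manifolds see Ginzburg \cite{Gi} and Bai--Shelukhin--Wilkins--Xu \cite{BSWX}.

Pelayo and Rezakhanlou \cite{PR18} replaced periodicity by stationarity. They proved a random Poincar\'e--Birkhoff Theorem on the strip and proposed a stochastic Conley--Zehnder Theorem as the next step. In \cite{PR25} they stated it as their ``Meta-Goal'': a stationary ergodic symplectic map of $\bR^{2d}$, homologous to the identity and with bounded displacement of mean zero, should have infinitely many fixed points. Their results concern maps that admit a generating function without auxiliary variables. For these they obtain Kac--Rice type density formulas and, under regularity assumptions, fixed points in the quasiperiodic case. We know of no earlier existence theorem for general finitely dependent Hamiltonians, and of no stochastic version of the Conley Conjecture.

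There are two difficulties. Minimax sequences may escape to infinity. Moreover, the actions and mean indices of the fixed points may be dense in intervals, whereas the classical proofs of the Conley Conjecture rely on gaps between these numbers. We deal with both by percolation and the Lov\'asz Local Lemma.

\subsection{Set up}

Let $n=2d$, let $J$ be the standard symplectic matrix, and let $Q_r=[-r,r]^n$. Cubes are closed and parallel to the axes. Distances between subsets of $\bR^n$ are measured in the norm $|\cdot|_\infty$.

Our random field is either a smooth Hamiltonian $H\colon\bT\times\bR^n\to\bR$, where $\bT=\bR/\bZ$, or a ${\rm C}^1$ map $u\colon\bR^n\to\bR^n$. We write $\Omega$ for the space of fields, with the ${\rm C}^\infty_{\rm loc}$ or ${\rm C}^1_{\rm loc}$ topology respectively, and $\tau_a$ for translation by $a$ in space. Throughout, $\bP$ is a Borel probability measure on $\Omega$ that is \emph{invariant and ergodic under} $(\tau_a:a\in\bZ^n)$. The completed $\sigma$-algebra generated by the restriction of the field to $U\subset\bR^n$ is denoted by $\cF(U)$.

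A set $Z\subset\bR^n$ has \emph{positive density} if
\[
\liminf_{R\to\infty}R^{-n}\,\#\{a\in\bZ^n\cap Q_R : Z\cap(a+[0,1)^n)\neq\varnothing\}>0 .
\]
By the Ergodic Theorem, a translation equivariant random set either is almost surely empty or almost surely has positive density.

\subsection{Definitions}

\begin{definition}
The law $\bP$ has \emph{range} $\ell>0$ if $\cF(U)$ and $\cF(V)$ are independent whenever $\dist(U,V)\geq\ell$.
\end{definition}

\begin{definition}\label{screened}
The law $\bP$ is \emph{screened} if for every $r$ there is $r'>r$ with the following property. For every $\e>0$ there is $\delta>0$ such that
\[
\bP(E\cap F)\leq\e\,\bP(F)\quad\text{whenever } E\in\cF(Q_r),\ \bP(E)\leq\delta,\ F\in\cF(\bR^n\setminus Q_{r'}).
\]
\end{definition}

Laws of finite range are screened. The definition requires no decay of correlations. It also holds for Gibbsian fields at any temperature, and for any ergodic arrangement of finitely many building blocks (Appendix~B).

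\begin{definition}
Let $\alpha(L)$ be the supremum of $|\bP(E\cap F)-\bP(E)\bP(F)|$ over $E\in\cF(U)$ and $F\in\cF(V)$, where $U,V$ are cubes of side $L$ at distance at least $L$. The law is \emph{logarithmically mixing} if $\alpha(L)=O((\log L)^{-\beta})$ for some $\beta>8d$.
\end{definition}

A \emph{$k$-periodic orbit} of $H$ is a $k$-periodic solution of $\dot z=J\nabla H(t,z)$. Periods are positive integers, and densities of orbits refer to the points $z(0)$. The \emph{action} of a $1$-periodic orbit is $\int_0^1(H+\frac12\langle J\dot z,z\rangle)\,\dd t$. The orbit is \emph{nondegenerate} if $1$ is not an eigenvalue of its linearized time-one map. We say that the $1$-periodic orbits are \emph{isolated} if each bounded set contains finitely many of them. This holds if they are all nondegenerate.

\subsection{Theorems}

Our first theorem is the Meta-Goal for screened laws and for mixing laws. The assumption that the map is homologous to the identity turns out to be unnecessary.

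\begin{theoremL}\label{A}
Suppose that, almost surely, $u$ is bounded and $\Phi=\id+u$ is a ${\rm C}^1$ symplectic diffeomorphism of $\bR^{2d}$. Suppose that $\bE\int_{[0,1]^{2d}}u(x)\,\dd x=0$. If $\bP$ is screened or logarithmically mixing, then almost surely the fixed points of $\Phi$ have positive density.
\end{theoremL}

The second theorem is a stochastic Conley--Zehnder Theorem. Except in (4), we do not assume that $H$ or its derivatives are bounded, or that its flow is complete.

\begin{theoremL}\label{B}
Let $H$ be a random Hamiltonian on $\bR^{2d}$ with a screened law.
\begin{enumerate}[{\rm (1)}]
\item Almost surely, the $1$-periodic orbits have positive density.
\item If they are almost surely isolated, there are $2d+1$ disjoint intervals such that, almost surely, the orbits with action in each of them have positive density.
\item If they are almost surely nondegenerate, then for every integer $j\in[-d,d]$ the orbits of Conley--Zehnder index $j$ almost surely have positive density.
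\item Suppose that $\bP$ has range $\ell$ and that $|\nabla H|\leq M$ almost surely. Let $L\geq\ell+2M$ be an integer. Then for every cube $C$ of side $L$,
\[
\bP\big(\text{a $1$-periodic orbit starts in }C\big)\geq\frac{1}{{\rm e}\cdot 9^{d}} .
\]
Under the hypothesis of {\rm (3)}, the same bound holds for orbits of each index $j\in[-d,d]$.
\end{enumerate}
\end{theoremL}

Averaging (4) over the position of $C$ gives at least ${\rm e}^{-1}(3L)^{-2d}$ fixed points per unit volume. As in the Arnol'd Conjecture, the bound does not otherwise depend on the Hamiltonian.

The third theorem is a stochastic version of the Conley Conjecture. It allows arbitrarily degenerate orbits.

\begin{theoremL}\label{C}
Let $H$ be a random Hamiltonian on $\bR^{2d}$ with a screened law, and suppose that its $1$-periodic orbits are almost surely isolated. Then there is $k_0$ such that, almost surely, for every prime $k\geq k_0$ the orbits of minimal period $k$ have positive density.
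\end{theoremL}

\begin{remark}
We make no claim for arbitrary ergodic laws. In particular, quasiperiodic laws are in general neither screened nor mixing, so our results do not contain the quasiperiodic results of \cite{PR25}.
\end{remark}

\begin{remark}
Like \cite{PR18}, we use Chaperon's method of generating functions \cite{Ch84}, here in the midpoint form found, for instance, in \cite{Al}. The iteration theory of Section~\ref{iter} is known \cite{Bo,SZ,Ma15}; we give short proofs adapted to this form. Lemma~\ref{perc} is a positivity statement for a time constant in dependent first passage percolation, of the kind proved in \cite{GT,DG,AP}. Section~\ref{secC} combines the index argument of \cite{SZ} with Hingston's degenerate maxima \cite{Hi}. Its Steps 2 and 3 adapt Mazzucchelli's proof \cite{Ma13} of her theorem. The main new ingredients are the passage from a random Hamiltonian to a single Hamiltonian with uniform estimates (Section~\ref{secU}), and the use of percolation to confine the minimax (Section~\ref{secA}).
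\end{remark}

Section~\ref{secG} develops the generating functions, and Section~\ref{secA} proves Theorem~\ref{A}. Sections~\ref{secU}--\ref{secC} prove Theorems~\ref{B} and~\ref{C}, and are independent of Section~\ref{secA}. Appendix~A states the classical tools we use. Appendix~B gives examples.

\section{Calculus of generating functions}\label{secG}

\subsection{Composition}

Call a ${\rm C}^1$ symplectic diffeomorphism $\psi$ of $\bR^n$ \emph{small} if $\psi-\id$ is bounded and $\|{\rm D}\psi-I\|\leq\frac12$. Then $z\mapsto(z+\psi(z))/2$ is a diffeomorphism, and there is a ${\rm C}^2$ function $h$, with bounded first and second derivatives, such that
\[
\psi(z)-z=J\nabla h\Big(\frac{z+\psi(z)}2\Big).
\]
The function $h$ is itself bounded in the two cases that we need. If $\psi$ has compact support, $h$ is constant near infinity. If $\psi$ is a short time flow map of a Hamiltonian $H$ bounded in ${\rm C}^2$, we obtain $h$ from the Hamilton--Jacobi equation $\partial_th=H(t,w+\frac12J\nabla h)$ with initial value $0$. In that case, along a trajectory starting at $z_0$, the value of $h$ at the midpoint of the endpoints is
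\begin{equation}\label{hact}
\int\Big(H+\tfrac12\langle J\dot z,z-z_0\rangle\Big)\dd t .
\end{equation}

Let $K$ be odd, and let $\Psi=\psi_K\circ\dots\circ\psi_1$, where the $\psi_j$ are small and their functions $h_j$ are bounded. For $w=(w_1,\dots,w_K)\in(\bR^n)^K$ set
\[
S(w)=\sum_{j=1}^Kh_j(w_j)+B_K(w),\qquad B_K(w)=2\sum_{i<j}(-1)^{i+j}\langle Jw_i,w_j\rangle .
\]
Since $K$ is odd, there is a unique closed polygon $z_1,\dots,z_K,z_{K+1}=z_1$ with $w_j=(z_j+z_{j+1})/2$. Direct computation gives
\begin{equation}\label{grad}
\nabla_{w_j}B_K=J(z_{j+1}-z_j),\qquad J\nabla_{w_j}S=J\nabla h_j(w_j)-(z_{j+1}-z_j).
\end{equation}
We use the linear coordinates
\[
x=z_1=\sum_j(-1)^{j-1}w_j,\qquad \xi=w-(x,\dots,x).
\]
Here $\xi$ lies in the space $E$ of sequences whose alternating sum vanishes.

\begin{lemma}\label{gf}
The following hold.
\begin{enumerate}[{\rm (i)}]
\item On the Fourier mode $w_j={\rm e}^{2\pi\ii mj/K}a$, $a\in\bC^n$, the Hessian of $B_K$ acts as $2\tan(\pi m/K)\,\ii J$.
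\item $S=B(\xi)+G(x,\xi)$, where $B$ is a nondegenerate quadratic form on $E$ of index $d(K-1)$, and $G$ is bounded in ${\rm C}^2$.
\item Let $w(z)$ be the sequence of midpoints of the orbit $z,\psi_1(z),\dots,\Psi(z)$. Then $z\mapsto w(z)$ is a bijection onto $\{\nabla_\xi S=0\}$, and at $w(z)$ we have
\[
x=\frac{z+\Psi(z)}2,\qquad J\nabla_xS=\Psi(z)-z .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On the given mode, $z_{j+1}-z_j=2\ii\tan(\pi m/K)w_j$, so (i) follows from \eqref{grad}. Hence the kernel of $B_K$ consists of the constant sequences, and every other mode has signature $(d,d)$. This gives (ii).

The condition $\nabla_\xi S=0$ means that $\nabla_{w_j}S=(-1)^{j-1}p$ for some $p\in\bR^n$, and then $\nabla_xS=p$. Put $y_j=z_j+\frac12(-1)^jJp$ for $1\leq j\leq K+1$. This sequence also has midpoints $w_j$. By \eqref{grad} the condition becomes $y_{j+1}-y_j=J\nabla h_j(w_j)$, that is, $y_{j+1}=\psi_j(y_j)$. Since $y_1=x-\frac12Jp$ and $y_{K+1}=x+\frac12Jp$, we obtain (iii).
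\end{proof}

In particular, critical points of $S$ correspond to fixed points $x$ of $\Psi$. We choose an inner product on $E=E^+\oplus E^-$ for which $B=|\xi^+|^2-|\xi^-|^2$, and use the product metric on $\bR^n\times E$.

\subsection{Indices and iteration}\label{iter}

Fix a critical point of $S$, and let $P$ be the derivative of $\Psi$ at the corresponding fixed point. In the coordinates $(x,\xi)$ consider the matrices
\[
\cM(t)={\rm D}^2S+t\,(\ii J\oplus0),
\]
which are Hermitian for real $t$. The proof of Lemma~\ref{gf}(iii) is algebraic, so it applies to the complexified linearizations. It shows that for $t\in\bC$,
\begin{equation}\label{ker}
\ker\cM(t)\cong\{v\in\bC^n:(1-\ii t/2)Pv=(1+\ii t/2)v\}.
\end{equation}
It also shows that $S_{\xi\xi}$ is singular if and only if $-1$ is an eigenvalue of $P$. Thus $\det\cM(t)$ is a nonzero polynomial of degree at most $2d$. Its coefficient of $t^{2d}$ is $\pm\det S_{\xi\xi}$.

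Write $\ind$ for the number of negative eigenvalues, and define
\[
\Lambda(t)=\ind\cM(t)-dK,\quad \mu=\Lambda(0),\quad \nu=\dim\ker\cM(0),\quad \Delta=\int_0^1\Lambda(2\tan\pi s)\,\dd s .
\]
The function $\Lambda$ has finitely many jumps, and complex conjugation shows that it is even.

\begin{lemma}\label{ineq}
We have $\Delta-d\leq\mu\leq\mu+\nu\leq\Delta+d$. If $\mu+\nu=\Delta+d$, then $1$ is the only eigenvalue of $P$.
\end{lemma}

\begin{proof}
For real $t\neq0$, the matrix $\cM(t)-\cM(0)$ has $d$ positive and $d$ negative eigenvalues. Hence $\Lambda(t)-d\leq\mu\leq\mu+\nu\leq\Lambda(t)+d$ whenever $\cM(t)$ is invertible. Integration gives the inequalities.

In the case of equality, $\Lambda(t)=\mu+\nu-d$ for small $t>0$. By Rellich's theorem the eigenvalues of $\cM(t)$ form analytic branches. Exactly $d$ of the branches that vanish at $0$ are positive for small $t>0$. Suppose that $a$ of them have positive derivative at $0$; the other $d-a$ vanish to order at least two. The derivatives of the vanishing branches are the eigenvalues of the compression of $\ii J\oplus0$ to $\ker\cM(0)$. In a real basis this is a purely imaginary Hermitian matrix, so its spectrum is symmetric. Therefore $a$ further branches vanish at $0$ with negative derivative.

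It follows that $\det\cM(t)$ vanishes at $0$ to order at least $2d$. It is thus a nonzero multiple of $t^{2d}$. This excludes the eigenvalue $-1$, and by \eqref{ker} every other eigenvalue different from $1$.
\end{proof}

For odd $k$, let $S_k$ be the function associated with the sequence $\psi_1,\dots,\psi_K$ repeated $k$ times. Group its variables into $k$ blocks, with coordinates $(x_l,\xi_l)$ in block $l$. The definition of $B_K$ gives
\begin{equation}\label{block}
S_k=\sum_{l=1}^kS(x_l,\xi_l)+B_k(x_1,\dots,x_k).
\end{equation}
By Lemma~\ref{gf}(i), the Hessian of $S_k$ at the iterated critical point is equivalent to the direct sum of the $\cM(t_m)$, where $t_m=2\tan(\pi m/k)$ and $0\leq m<k$. Its indices are therefore
\begin{equation}\label{bott}
\mu_k=\sum_{m}\Lambda(t_m),\qquad \nu_k=\sum_m\dim\ker\cM(t_m).
\end{equation}
In particular $\mu_k/k\to\Delta$. So the number $\Delta$ attached to the $k$-th iterate is $k\Delta$, and Lemma~\ref{ineq} yields
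\begin{equation}\label{range}
[\mu_k,\mu_k+\nu_k]\subset[k\Delta-d,k\Delta+d].
\end{equation}

Suppose that the $\psi_j$ are the successive time-$1/K$ maps of a Hamiltonian. By \eqref{hact} and \eqref{grad}, the critical values of $S$ are the actions of the $1$-periodic orbits. The number $\Delta$ is the usual \emph{mean index} of the orbit. For a nondegenerate orbit, $\mu$ is the Conley--Zehnder index, normalized to equal $d$ at a maximum of a small autonomous Hamiltonian \cite{RS,Th,Ma15}. Both depend only on the linearized flow along the orbit.

\section{Proof of Theorem \ref{A}}\label{secA}

By ergodicity there is a constant $M$ with $|u|\leq M$ almost surely. Write $\omega(v,v')=\langle J^{-1}v,v'\rangle$ for the symplectic form. The continuous $1$-form
\[
\sigma=\omega\big(u,\dd z+\tfrac12\dd u\big)
\]
has differential $\Phi^*\omega-\omega=0$. Hence $\sigma=\dd A$ for a ${\rm C}^1$ function $A$, the \emph{action} of $\Phi$. Our first lemma relates the slope of $A$ to the average of $u$.

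\begin{lemma}\label{flux}
There is $C=C(d,M)$ such that, for every smooth $f$ with compact support,
\[
\Big|\int f\,(u-J\nabla A)\,\dd z\Big|\leq C\int|\nabla f|\,(1+|{\rm D}u|)^{2d}\,\dd z .
\]
\end{lemma}

\begin{proof}
All forms below are continuous and have continuous distributional differentials, so the Leibniz rule and Stokes' formula apply. On $\bR^n\times[0,1]$ put
\[
\Xi(z,s)=z+su(z),\qquad \omega_1=\Xi^*\omega,\qquad\omega_0=\omega+\dd s\wedge\sigma .
\]
Both $\omega_0$ and $\omega_1$ are closed. We have
\[
\omega_1-\omega=\dd\Big(s\,\omega(u,\dd z)+\tfrac{s^2}2\,\omega(u,\dd u)\Big).
\]
Thus $\omega_1-\omega_0=\dd\vartheta$, where $\vartheta=\frac12(s^2-s)\,\omega(u,\dd u)$ vanishes at $s=0$ and $s=1$.

Let $\lambda$ be a coordinate function on $\bR^n$. The form $\omega_1^d\wedge\dd(\lambda\circ\Xi)$ is the pullback of an $(n+1)$-form on $\bR^n$, so it is zero. Consequently
\[
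\omega_0^d\wedge\dd(\lambda\circ\Xi)=-\dd\Big(\vartheta\wedge\sum_{i=0}^{d-1}\omega_0^i\wedge\omega_1^{d-1-i}\wedge\dd(\lambda\circ\Xi)\Big).
\]
Since $\sigma=\omega(J\nabla A,\cdot)$, we have $d\,\sigma\wedge\omega^{d-1}\wedge\dd\lambda=-\lambda(J\nabla A)\,\omega^d$. So the left side equals
\[
\dd s\wedge\Big(\lambda(u-J\nabla A)\,\omega^d-s\,d\cdot\dd\big(\lambda(u)\,\sigma\wedge\omega^{d-1}\big)\Big).
\]
Multiply by $f(z)$ and integrate the two exact terms by parts. There are no boundary terms, and the primitives are bounded by $C(1+|{\rm D}u|)^{2d}$.
\end{proof}

We argue by contradiction, and assume for the rest of this section that $\Phi$ almost surely has no fixed point. For $\e>0$ define the closed set
\[
\cW=\{x : |u|\geq\e\text{ and }|{\rm D}u|\leq1/\e\text{ on the closed ball of radius }M+1\text{ about }x\}.
\]
As $\e\to0$, the probability that $\cW$ contains a given cube tends to one. The \emph{cost} of a polygonal path is the length of its part in $\cW$. Let $D(x,y)$ be the infimum of the costs of paths from $x$ to $y$.

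\begin{lemma}\label{perc}
There are $\e,\delta>0$ and sequences $R_k\to\infty$ and $L_k=o(R_k)$ such that, almost surely, for all large $k$,
\[
D(x,y)\geq\delta\,(|x-y|_\infty-L_k)\qquad\text{for all }x,y\in Q_{R_k}.
\]
\end{lemma}

\begin{proof}
\emph{Case 1} (\emph{$\bP$ is screened}). Call $a\in\bZ^n$ defective if $a+Q_1\not\subset\cW$. This event belongs to $\cF(a+Q_r)$ with $r=M+2$. In any finite set of sites, a fixed proportion can be chosen pairwise more than $r+r'$ apart. Applying Definition~\ref{screened} to these one at a time, we see that any $m$ given sites are all defective with probability at most $p^m$, where $p\to0$ as $\e\to0$.

Call $a,b$ adjacent if $|a-b|_\infty=1$. At most $C^m$ connected sets of $m$ sites contain a given site. Take $\e$ small. By the Borel--Cantelli Lemma, almost surely for large $k$, every connected set of $m\geq\sqrt k$ sites that meets $Q_{k+1}$ has at least $m/2$ nondefective sites.

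Consider a path joining $x,y\in Q_k$ with $|x-y|_\infty\geq\sqrt k\geq3$. The sites $a$ such that it meets $a+Q_{1/2}$ form a connected set with at least $|x-y|_\infty$ elements. For each of them the path has length at least $\frac12$ in $a+Q_1$, and these cubes overlap at most $3^n$ times. So we may take $R_k=k$, $L_k=\sqrt k$ and $\delta=1/(4\cdot3^n)$.

\emph{Case 2} (\emph{$\bP$ is logarithmically mixing}). Fix $s>1$ with $4ns<\beta$. For a large $k_*$ set
\[
\lambda_k=\lceil(k+k_*)^s\rceil,\quad L_0=m_0=\lceil{\rm e}^{k_*}\rceil,\quad L_{k+1}=\lambda_kL_k,\quad m_{k+1}=(\lambda_k-20)m_k,
\]
and $N_k=(5\lambda_k)^{2n}$. Since $\log L_k\geq k+k_*$, we can choose $k_*$ so that $L_0\geq M+1$ and, for all $k$,
\[
\lambda_k>20,\qquad N_{k+1}\leq2N_k,\qquad\alpha(6L_k)\leq(4N_k)^{-2}.
\]
Note that $m_k\geq\delta L_k$, where $\delta=\prod_k(1-20/\lambda_k)>0$.

Call $x$ \emph{$k$-bad} if some path from $x$ to the boundary of $x+Q_{L_k}$ costs less than $m_k$. Let $p_k$ be the probability that $Q_{L_k}$ contains a $k$-bad point. This event belongs to $\cF(Q_{3L_k})$. On a path from $x$, let $x_i$ be the first point with $|x_i-x|_\infty=iL_k$. The piece from $x_i$ to $x_{i+1}$ costs at least $m_k$ unless $x_i$ is $k$-bad.

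If $x\in Q_{L_{k+1}}$ is $(k+1)$-bad, then more than $20$ of the points $x_i$, $i<\lambda_k$, on the corresponding path are $k$-bad. Hence $Q_{2L_{k+1}}$ contains two $k$-bad points at distance at least $20L_k$. Rounding them to $L_k\bZ^n$ gives
\[
p_{k+1}\leq N_k\big(p_k^2+\alpha(6L_k)\big).
\]
Choose $\e$ so small that $p_0\leq(4N_0)^{-1}$. By induction, $p_k\leq(4N_k)^{-1}$ for all $k$.

The probability that $Q_{2L_{k+1}}$ contains a $k$-bad point is at most $(5\lambda_k)^np_k$, which is summable. If it contains none, the same subdivision of paths gives $D(x,y)\geq m_k\lfloor|x-y|_\infty/L_k\rfloor$ for $x,y\in Q_{R_k}$, where $R_k=L_{k+1}/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Fix a realization that has no fixed point, satisfies Lemma~\ref{perc}, and for which $u(R\,\cdot)$ tends weakly to $0$ as $R\to\infty$. The last property holds almost surely by the Ergodic Theorem. Write $R=R_k$, and let $\cW^+$ be the closed Euclidean $1$-neighborhood of $\cW$. Constants denoted by $C$, or implicit in $O(\cdot)$, may depend on the realization but not on $k$.

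\step{1}{Functions that vary only near $\cW$}
Let $f\geq0$ be Lipschitz on $Q_1$, with constant $l$ for the norm $|\cdot|_\infty$. We claim that there are smooth functions $f_k\geq0$ with
\begin{equation}\label{approx}
|\nabla f_k|\leq C,\qquad\nabla f_k=0\text{ outside }\cW^+,\qquad\sup_{Q_R}|f_k-Rf(\cdot/R)|=o(R).
\end{equation}
Indeed, the function
\[
x\mapsto\inf_{y\in Q_R}\big(Rf(y/R)+l\,\delta^{-1}D(x,y)\big)
\]
is $l/\delta$-Lipschitz and is locally constant outside $\cW$. By Lemma~\ref{perc} it lies between $Rf(\cdot/R)-lL_k$ and $Rf(\cdot/R)$ on $Q_R$. Mollify it at scale $1$. If $f$ is supported in the interior of $Q_1$, we first set the function equal to zero outside $Q_R$, so that $f_k$ is supported in $Q_R$ for large $k$.

\step{2}{A generating function without an isotopy}
We use Whitehead's commutator trick. On $\bR^n\times\bR^n$, the Hamiltonian $\frac\pi4|z-z'|^2$ generates a unitary flow whose time-one map exchanges the two factors. Multiply it by $\chi(\cdot/R')$, where $\chi$ has compact support and equals $1$ near the closed unit ball. By scaling, the resulting flow $\rho_t$, $0\leq t\leq1$, has a Lipschitz constant $l_0$ independent of $R'$. Put
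\[
\Psi_t=(\Phi\times\id)\circ\rho_t\circ(\Phi\times\id)^{-1}\circ\rho_t^{-1}.
\]
This is a ${\rm C}^1$-continuous path of symplectic maps with a common compact support. It starts at the identity and satisfies $|\Psi_t-\id|\leq(1+l_0)M$. On the ball of radius $R'-M$ we have $\Psi_1=\Phi\times\Phi^{-1}$.

Subdivide the path and apply Lemma~\ref{gf} in dimension $2n$. This gives a function $\tilde S(x,x',\xi)$. Set $S(x,\xi)=\tilde S(x,0,\xi)$; it has the form $B(\xi)+G(x,\xi)$ with $G$ bounded in ${\rm C}^2$.

Take $R'$ much larger than $R$. By the bound on the displacement, every point with $x\in Q_R$ and $\nabla_\xi S=0$ comes from a point $(z,z')$ of the ball on which $\Psi_1=\Phi\times\Phi^{-1}$. On that ball, Lemma~\ref{gf}(iii) shows that $\tilde S(w(z,z'))=A(z)+A'(z')$ up to a constant, where $A'$ is the action of $\Phi^{-1}$. We subtract the constant from $S$. Since $x'=0$ forces $|z'|\leq M$, each such point satisfies
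\begin{equation}\label{fib}
|z-x|\leq M,\qquad J\nabla_xS=u(z),\qquad|S-A(z)|\leq C .
\end{equation}
If in addition $x\in\cW^+$, then the definitions of $\cW$ and $\sigma$ give
\begin{equation}\label{fibW}
|\nabla_xS|\geq\e,\qquad|S-A(x)|\leq C .
\end{equation}

\step{3}{The fiberwise minimax is sublinear}
Let $\Gamma$ be the set of continuous maps $\gamma\colon E^-\to E$ such that $\gamma(\xi)-\xi$ is bounded. By Brouwer's theorem, the image of each $\gamma\in\Gamma$ meets $E^+$. Hence
\[
c_k(x)=\inf_{\gamma\in\Gamma}\ \sup_{\xi\in E^-}S(x,\gamma(\xi))
\]
is finite. This is the graph selector of Sikorav and Chaperon \cite{Ch91}. The vector field $Y=-\nabla_\xi S/(1+|\nabla_\xi S|)$ is bounded, so its flow preserves $\Gamma$. Since $|\nabla_\xi S|\to\infty$ as $|\xi|\to\infty$, the usual deformation argument shows that $c_k(x)$ is a critical value of $S(x,\cdot)$.

On $Q_R\times E$ the function $|\nabla_xS|$ is bounded. By \eqref{fib} and compactness, it is at most $M+1$ wherever $|\nabla_\xi S|$ is small enough. Move $x$ along a segment of $Q_R$ at unit speed, and move $\xi$ by a sufficiently large multiple of $Y$. Then $S$ increases at rate at most $M+1$. Thus $c_k$ is $(M+1)$-Lipschitz on $Q_R$. By \eqref{fib} and \eqref{fibW}, $|c_k(0)|\leq C$, and $|c_k-A|\leq C$ on $Q_R\cap\cW^+$.

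Let $c_\infty$ be a uniform limit on $Q_1$ of a subsequence of $R^{-1}c_k(R\,\cdot)$. Let $f\geq0$ be smooth and supported in the interior of $Q_1$. Since $\nabla f_k$ is supported where ${\rm D}u$ and $c_k-A$ are bounded, integration by parts and Lemma~\ref{flux} give
\[
J\int f_k\nabla c_k=J\int f_k\nabla A+O(R^n)=\int f_k\,u+O(R^n)=o(R^{n+1}).
\]
Therefore $\int f\,\nabla c_\infty=0$. So $c_\infty$ is constant, and $c_\infty(0)=0$. We have proved
\begin{equation}\label{sub}
\sup_{Q_R}|c_k|=o(R).
\end{equation}

\step{4}{Confining the minimax}
Apply Step 1 to $f(x)=|x|_\infty$. Put $g=\kappa f_k$, where $\kappa>0$ is independent of $k$ and so small that $|\nabla g|<\e$. The function $F=S+g(x)$ has no critical point over $Q_R$. Where $\nabla g=0$, a critical point would give a fixed point of $\Phi$ by \eqref{fib}. Where $\nabla g\neq0$, it would contradict \eqref{fibW}.

Take $k$ large and choose a regular value $t\in[\kappa R/2,2\kappa R/3]$ of $g$. The compact set $U=\{x\in Q_R:g(x)\leq t\}$ contains $0$ and lies in the interior of $Q_R$. Put $b=\kappa R/4$. If $x\in U$ and $g(x)=t$, then $x\in\cW^+$. By \eqref{fibW} and \eqref{sub}, all critical values of $F(x,\cdot)$ then exceed $b$. On the other hand, there is $\gamma\in\Gamma$ with $F(0,\gamma(\cdot))<b$.

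The bounded, locally Lipschitz vector field
\[
-\frac{\big((t-g)\nabla_xF,\ \nabla_\xi F\big)}{1+|\nabla F|}
\]
has a flow that preserves $U\times E$. By the preceding two paragraphs it strictly decreases $F$ at every point of $\{F\leq b\}$. The rate of decrease is bounded away from zero, since $U$ is compact and the rate tends to infinity with $|\xi|$. So the flow carries $\{0\}\times\gamma(E^-)$ below any given level. But at each time the $\xi$-component of the deformed map belongs to $\Gamma$. It therefore meets $E^+$, where $F\geq-\sup|G|$. This contradiction proves Theorem~\ref{A}.
\end{proof}

\section{From random Hamiltonians to tame Hamiltonians}\label{secU}

A typical realization of $H$ satisfies no uniform estimates, because every event of positive probability occurs somewhere. We construct an atypical realization that obeys the same almost sure local rules and has the uniformity of a periodic Hamiltonian.

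\subsection{Uniform bounds for local variables}

A \emph{local variable} is a universally measurable function, with values in $[0,\infty]$, of the restriction of $H$ to $\bT\times C$ for some cube $C$.

\begin{lemma}\label{unif}
Let $\bP$ be screened, and let $X_1,X_2,\dots$ be almost surely finite local variables. Then there is $H_*\in\Omega$ such that
\[
\sup_{a\in\bZ^n}X_i(\tau_aH_*)<\infty\qquad\text{for every }i .
\]
Suppose in addition that $\bP$ has range $\ell$ and that $L$ is a positive integer. Let $E_0$ be an event determined by the restriction to a cube of side $2L-\ell$, with $\bP(E_0)<1/({\rm e}\,3^n)$. Then we can also require that $\tau_aH_*\notin E_0$ for all $a\in L\bZ^n$.
\end{lemma}

\begin{proof}
We treat both statements together; for the first, omit everything with index $0$. Let $X_i$ depend on the cube $C_i=Q_{r_i}$, where $r_i\geq i$. Let $C_0$ be the cube of $E_0$. We shall choose compact sets $K_i\subset{\rm C}^\infty(\bT\times C_i)$ and avoid the open events
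\[
A_{i,a}=\{H : \tau_aH|_{C_i}\notin K_i\}.
\]
Here $a\in\bZ^n$ if $i\geq1$, and $a\in L\bZ^n$ if $i=0$. We say that $A_{i,a}$ has type $i$ and cube $a+C_i$. By inner regularity, choose $K_0$ disjoint from $E_0$ with $\bP(A_{0,0})<1/({\rm e}\,3^n)$.

For $i\geq1$, the neighbors of $A_{i,a}$ are the other events whose cubes meet $a+Q_{r_i'}$, with $r_i'$ as in Definition~\ref{screened}. The neighbors of $A_{0,a}$ are the other events whose cubes lie at distance less than $\ell$ from $a+C_0$. An event of type $0$ has at most $3^n-1$ neighbors of type $0$. An event of type $i\geq0$ has at most $b_i$ neighbors of type $0$, and at most $b_ir_j^n$ of type $j\geq1$, for a constant $b_i$.

Give the events of type $i$ the weight $x_i$. Put $x_0=3^{-n}$, so that
\[
x_0(1-x_0)^{3^n-1}>1/({\rm e}\,3^n).
\]
Choose $x_j\in(0,\frac12)$, $j\geq1$, with $\sum_jx_jr_j^n$ so small that the events of type $0$ satisfy the hypothesis \eqref{LLL} of the Local Lemma. Here we use that they are independent of their non-neighbors.

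For each $i\geq1$, the product of the factors $1-x_j$ over the neighbors of $A_{i,a}$ is bounded below by a number $\pi_i>0$. Apply Definition~\ref{screened} with $r=r_i$ and $\e=x_i\pi_i$, and call the resulting number $\delta_i$. By inner regularity, choose $K_i$ so that $X_i$ is bounded on $K_i$ and $\bP(A_{i,0})\leq\delta_i$. Now all the events satisfy \eqref{LLL}.

Enumerate the events. By the Local Lemma there is a field $H_m$ that avoids the first $m$ of them. For each $i$, the restrictions $H_m|_{C_i}$ eventually lie in $K_i$. Since $r_i\to\infty$, a subsequence converges in $\Omega$. The events are open, so the limit $H_*$ avoids them all.
\end{proof}

\subsection{Tame Hamiltonians}

\begin{definition}
A Hamiltonian $H$ is \emph{tame} if it is bounded together with its first two space derivatives, and if its time-one map $\varphi$ satisfies
\begin{equation}\label{tame}
\inf\{|\varphi^k(z)-z| : \dist(z,\Fix\varphi^k)\geq\e\}>0\qquad\text{for all }k\geq1,\ \e>0 .
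\end{equation}
The distance to the empty set is $\infty$. A tame Hamiltonian has \emph{gaps} if:
\begin{enumerate}[(G1)]
\item $\Fix\varphi$ is uniformly discrete;
\item the nonzero mean indices of the fixed points are bounded away from $0$;
\item the roots of unity that occur as eigenvalues of ${\rm D}\varphi$ at fixed points have bounded order.
\end{enumerate}
\end{definition}

By a \emph{kind} of periodic orbit we mean a Borel condition on its period, minimal period, action and linearized flow.

\begin{prop}\label{select}
Let $\bP$ be screened. Given countably many kinds of periodic orbit that almost surely do not occur, there is a tame Hamiltonian $H_*$ with no orbit of any of these kinds. If the $1$-periodic orbits are almost surely isolated, then $H_*$ can be chosen with gaps. An almost sure bound $|\nabla H|\leq M$, and the last conclusion of Lemma~\ref{unif}, can be imposed at the same time.
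\end{prop}

\begin{proof}
For positive integers $k,r$, let $Z_{k,r}$ be the compact set of initial points of the $k$-periodic orbits contained in $Q_r$. Apply Lemma~\ref{unif} to the following countable list of variables.
\begin{enumerate}[(a)]
\item The ${\rm C}^2$ norm of $H$ on $\bT\times Q_1$.
\item For all $k,r,m$: the supremum of $|z(k)-z(0)|^{-1}$ over solutions $z\colon[0,k]\to Q_r$ with $\dist(z(0),Z_{k,r})\geq1/m$. It is finite because these solutions form a compact set.
\item For all $r$ and each given kind: the variable equal to $\infty$ if $Q_r$ contains an orbit of that kind, and to $0$ otherwise. The bound $|\nabla H|\leq M$ is encoded in the same way.
\item If the $1$-periodic orbits are isolated, then for all $r$, three maxima over the finite set $Z_{1,r}$: of the inverse distances between distinct points, of $|\Delta|^{-1}$ over points with $\Delta\neq0$, and of the orders of the roots of unity that occur as eigenvalues.
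\end{enumerate}
Empty suprema are $0$. These variables are suprema of jointly Borel functions over Polish spaces, so they are universally measurable.

By (a), $H_*$ is bounded in ${\rm C}^2$. Hence for each $k$ there is $r$ such that solutions starting in $a+Q_2$ stay in $a+Q_r$ up to time $k$, for all $a\in\bZ^n$. With this $r$, the uniform bounds on (b) give \eqref{tame}, and those on (d) give (G1)--(G3). The bounds on (c) exclude the given kinds.
\end{proof}

\section{Fixed points of tame Hamiltonians}\label{secB}

Let $H$ be tame. Fix an odd $N\geq3$ such that the successive time-$1/N$ maps $\psi_1,\dots,\psi_N$ are small. Let $S=S_1$ and $S_k$ be as in Section~\ref{secG}. In Sections~\ref{s51} and~\ref{s52}, $k$ is odd and $\Fix\varphi^k$ is assumed to be uniformly discrete, possibly empty.

\subsection{The gradient}\label{s51}

For every $\e>0$,
\begin{equation}\label{PS}
\inf\{|\nabla S_k(w)| : \dist(w,\Crit S_k)\geq\e\}>0 .
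\end{equation}
To see this, put $e_j=J\nabla_{w_j}S_k$. By \eqref{grad}, $\psi_j(z_j-e_j/2)=z_{j+1}+e_j/2$. The maps $\psi_j$ are Lipschitz, so if $\nabla S_k$ is small then $\varphi^k(z_1)-z_1$ is small. By \eqref{tame}, $z_1$ is close to a fixed point of $\varphi^k$, and the whole polygon is close to its orbit. All these estimates are uniform in $w$.

\begin{lemma}\label{confine}
There is $\kappa>0$ with the following property. Let $\gamma\colon\bR^n\to\bR$ be smooth, with $|\nabla\gamma|\leq\kappa$ and $\gamma\to+\infty$ at infinity. Then there is a smooth $g$ with $|g-\gamma|\leq1$ such that $F=S_k+g(x)$ satisfies:
\begin{enumerate}[{\rm (i)}]
\item $F$ and $S_k$ have the same critical points, and $F-S_k$ is constant near each of them;
\item $F$ satisfies the Palais--Smale condition and has finitely many critical points below each level;
\item $g(x)=0$ if $\gamma$ vanishes on the unit ball about $x$.
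\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth Lipschitz map $\theta\colon\bR^n\to\bR^n$ with $|\theta-\id|\leq1$ that is constant on a ball of fixed radius about each point of $\Fix\varphi^k$. Put $g=\gamma\circ\theta$. For small $\kappa$, \eqref{PS} gives $|\nabla g|<|\nabla S_k|$ wherever $\nabla g\neq0$. This proves (i). A bound on $\nabla F$ bounds $\xi$, and an upper bound on $F$ then bounds $x$. This proves (ii), and (iii) is clear.
\end{proof}

\subsection{Indices and actions}\label{s52}

The critical groups $C_*$, and the facts (M1)--(M3) about them, are recalled in Appendix~A.

\begin{prop}\label{degrees}
For every integer $j\in[-d,d]$, the function $S_k$ has a critical point at which $C_{dNk+j}\neq0$.
\end{prop}

\begin{proof}
Write $S_k=B+G$, and let $C>1+\sup|G|$. Take a Morse function on $\bR^n$ that equals $|x|$ near infinity, has distinct critical values, and has a critical point of index $d+j$. Multiply it by a large constant, so that the value $c$ at this point is more than $4C$ away from the other critical values. Then dilate the variable, obtaining a function $\gamma$ with $|\nabla\gamma|\leq\kappa$.

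Let $F$ be given by Lemma~\ref{confine}, and put $F_0=\gamma(x)+B(\xi)$. Increasing $C$ slightly, we may assume that $c\pm2C$ are regular values of $F$. Since $|F-F_0|\leq C$, the sublevel sets satisfy
\[
(F_0^{c+C},F_0^{c-3C})\subset(F^{c+2C},F^{c-2C})\subset(F_0^{c+3C},F_0^{c-C}).
\]
The composite inclusion induces an isomorphism in homology. The outer pairs have nonzero homology in degree $(d+j)+d(Nk-1)=dNk+j$. So the middle pair does too, and the result follows from (M1).
\end{proof}

The space $\bR^n$ has no cup products to count. We replace them by the argument behind Lebesgue's covering theorem.

\begin{prop}\label{values}
If $\Fix\varphi$ is uniformly discrete, then $S$ has at least $n+1$ critical values.
\end{prop}

\begin{proof}
Suppose that the critical values lie among $n$ distinct numbers $c_1,\dots,c_n$. The flow $\eta_t$ of $-\nabla S$ is complete, since ${\rm D}^2S$ is bounded. Choose $r>0$ so that critical points are at least $4r$ apart. By \eqref{PS}, $|\nabla S|\geq\delta>0$ outside their $r$-balls.

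A piece of trajectory whose endpoints are at least $3r$ apart has length at least $r/2$ outside these balls. Thus $S$ drops by at least $r\delta/2$ along it. Choose $\e<r/2$ so that $|S-S(w)|<r\delta/4$ on the open $\e$-ball $U_w$ about each critical point $w$. Then no trajectory meets two different balls $U_w,U_{w'}$ with $S(w)=S(w')$.

Consider the box $\Pi=Q_R\times\{\xi\in E^-:|\xi|_\infty\leq R\}$, on which $S\leq\sup|G|$. Let $N_w$ be the relatively open set of points of $\Pi$ whose forward trajectory meets $U_w$. Along such a trajectory $S$ drops by a bounded amount before it reaches $U_w$. So $N_w$ lies within a distance $R_0$ of $w$, where $R_0$ is independent of $w$ and $R$. Take $R>R_0$.

For each $i$, the sets $N_w$ with $S(w)=c_i$ are disjoint, and finitely many of them are nonempty. Define a continuous function $f_i$ on $\Pi$ as follows. On each of these sets put $f_i=\pm\dist(\cdot,\Pi\setminus N_w)$, with the plus sign if and only if the $i$-th coordinate of $x(w)$ is nonnegative. Elsewhere put $f_i=0$. Then $\pm f_i\geq0$ on the face $x_i=\pm R$.

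Each coordinate $y$ of $\xi^-$ evolves according to $\dot y=2y+O(1)$. For large $R$ it therefore keeps its sign along trajectories that start on the faces $y=\pm R$. By the Poincar\'e--Miranda Theorem, for each $T>0$ there is a point of $\Pi$ at which $f_1,\dots,f_n$ and $\xi^-\circ\eta_T$ all vanish.

The forward trajectory of this point avoids every $U_w$. By \eqref{PS}, $S$ decreases along it at a rate bounded below independently of $T$. But $S\geq-\sup|G|$ at time $T$, because $\xi^-=0$ there. This is impossible for large $T$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

In (1)--(3) it suffices to show that orbits of the stated kind occur with positive probability.

(1) Otherwise Proposition~\ref{select} gives a tame Hamiltonian without fixed points. This contradicts Proposition~\ref{degrees} with $k=1$.

(2) Let $\Sigma$ be the set of real numbers each of whose neighborhoods contains, with positive probability, the action of a $1$-periodic orbit. This set is closed, and almost surely it contains all the actions. Proposition~\ref{select} gives a tame Hamiltonian with gaps whose actions lie in $\Sigma$. By Proposition~\ref{values}, $\Sigma$ has at least $2d+1$ points. Take disjoint intervals around them.

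(3) Otherwise we obtain a tame Hamiltonian with gaps whose $1$-periodic orbits are all nondegenerate and have $\mu\neq j$. By (M3) this contradicts Proposition~\ref{degrees}.

(4) Let $E_0$ be the event that some $1$-periodic orbit starts in $C$ and stays within distance $M$ of $C$. It is determined by a cube of side $L+2M\leq2L-\ell$. Suppose that $\bP(E_0)<1/({\rm e}\,3^n)$. Proposition~\ref{select} gives a tame $H_*$ with $|\nabla H_*|\leq M$ that avoids all translates of $E_0$ by $L\bZ^n$. The corresponding translates of $C$ cover $\bR^n$, so $H_*$ has no $1$-periodic orbit. This is a contradiction, as in (1). For a prescribed index, include the index in the definition of $E_0$ and conclude as in (3). \qed

\section{Periodic points of tame Hamiltonians}\label{secC}

The following deterministic result implies Theorem~\ref{C}.

\begin{theorem}\label{conley}
A tame Hamiltonian with gaps has an orbit of minimal period $k$ for every sufficiently large prime $k$.
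\end{theorem}

\begin{proof}
Suppose that $\Fix\varphi^k=\Fix\varphi$ for all $k$ in an infinite set $\cK$ of odd primes. By (G1), the results of Sections~\ref{s51} and~\ref{s52} apply to these $k$. By (G2) and (G3), after discarding finitely many primes, the following holds for each $k\in\cK$ and each fixed point. Either $\Delta=0$ or $k|\Delta|>2d+1$, and no eigenvalue of ${\rm D}\varphi$ other than $1$ is a $k$-th root of unity.

By \eqref{range}, the interval $[\mu_k,\mu_k+\nu_k]$ never contains $d+1$. It contains $d$ only if $\Delta=0$ and $\mu_k+\nu_k=d$. Put $m_k=dNk+d$. By (M3),
\begin{equation}\label{none}
C_{m_k+1}=0\quad\text{at every critical point of }S_k,\qquad k\in\cK .
\end{equation}
We shall contradict \eqref{none} for large $k$.

\step{1}{Finding a degenerate maximum}
Fix $k_1\in\cK$. By Proposition~\ref{degrees}, some critical point of $S_{k_1}$ has $C_{m_{k_1}}\neq0$. It is the iterate of a fixed point with $\Delta=0$ and $\mu_{k_1}+\nu_{k_1}=d$. Let $P$ be the derivative of $\varphi$ at this point. By Lemma~\ref{ineq}, the only eigenvalue of $P^{k_1}$ is $1$. By the choice of $\cK$, the same is true of $P$.

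It follows from \eqref{ker} that the even function $\Lambda$ is constant on $\bR\setminus\{0\}$. Its value there is $\Delta=0$. So \eqref{bott} gives
\begin{equation}\label{const}
\mu_k=\mu,\qquad\nu_k=\nu,\qquad\mu+\nu=d\qquad\text{for every odd }k .
\end{equation}
Moreover $S_{\xi\xi}$ is invertible. For large $t$ we have $\ind\cM(t)=d+\ind S_{\xi\xi}$, and hence $\ind S_{\xi\xi}=d(N-1)$.

Translate the fixed point to the origin, and add a constant to $H$ so that its action is $0$. By the Morse Lemma with parameters, there are local coordinates $(x,\zeta^+,\zeta^-)$, centered at the critical point, in which
\[
S=f(x)+|\zeta^+|^2-|\zeta^-|^2,\qquad\zeta^\pm\in\bR^{d(N-1)},\qquad f(0)=0 .
\]
By \eqref{const}, the index and nullity of ${\rm D}^2f(0)$ add up to $2d$. That is, ${\rm D}^2f(0)\leq0$. On the $k$-th power of this chart, \eqref{block} reads
\begin{equation}\label{local}
S_k=\sum_{l=1}^k\big(f(x_l)+|\zeta_l^+|^2-|\zeta_l^-|^2\big)+B_k(x_1,\dots,x_k).
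\end{equation}

Since $\nu_{k_1}=\nu$, the kernel of the Hessian of $S_{k_1}$ consists of the constant sequences in $\ker{\rm D}^2f(0)$. The manifold that defines the reduced function in (M3) is locally unique. It is therefore fixed pointwise by the cyclic shift, and so consists of constant sequences. Thus the reduced function of $S_{k_1}$ is $k_1$ times that of $f$. By (M3) it has a strict local maximum. As ${\rm D}^2f(0)$ is negative definite on a complement of its kernel, $f$ has a strict local maximum at $0$.

\step{2}{A cycle that can be pushed down}
Choose $r>0$ so that the chart contains $\{|x|\leq2r,\ |\zeta^\pm|\leq r\}$ and $f(x)<0$ for $0<|x|\leq2r$. Choose $\eta\in(0,r^2]$ with $f\leq-\eta$ on $\{r/2\leq|x|\leq2r\}$. Choose $\e\in(0,r/2]$ with $6\e^2\leq\eta/2$. Finally choose $c>0$ such that
\begin{equation}\label{quad}
f(x)\leq-c\,\big(|x|^2-\e^2/2\big)\qquad\text{for }|x|\leq2r .
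\end{equation}
None of these numbers depends on $k$. Now fix $k\in\cK$ with $ck\e^2/2\geq\eta$.

Let $V\subset(\bR^n)^k$ be the sum of the nonpositive eigenspaces of $B_k$. It has dimension $d(k+1)$. In the coordinates of \eqref{local}, define the convex cell
\[
\mathcal D=\big\{(x_l)\in V,\ \ |x_l|\leq r,\ \ \zeta_l^+=0,\ \ |\zeta_l^-|\leq r\ \text{ for all }l\big\}.
\]
Its dimension is $d(k+1)+kd(N-1)=m_k$. On $\mathcal D$ we have $S_k\leq0$, with equality only at the origin.

Take $a\in\bC^n$ with $\ii Ja=a$, and put $v_l={\rm Re}({\rm e}^{2\pi\ii l/k}a)$. These points form a regular polygon centered at $0$. Scale $a$ so that $|v_l|=\e$. By Lemma~\ref{gf}(i), $v=(v_l)$ is an eigenvector of $B_k$ orthogonal to $V$, and
\[
B_k(v)=k\tan(\pi/k)\,\e^2\leq6\e^2\leq\eta/2 .
\]
Translate $\mathcal D$ by $sv$, $0\leq s\leq1$, in the variables $x_l$. The translates stay in the chart, and $B_k\leq\eta/2$ on them. We claim that
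\begin{equation}\label{push}
S_k\leq\eta/2\ \text{ on }\mathcal D+sv,\qquad S_k\leq-\eta/2\ \text{ on }(\partial\mathcal D+sv)\cup(\mathcal D+v).
\end{equation}
The first bound is immediate from \eqref{local}. At a point of $\partial\mathcal D$, either some $|\zeta_l^-|=r$, or some $|x_l|=r$ and then $|x_l+sv_l|\geq r/2$. In both cases one term of the sum in \eqref{local} is at most $-\eta$. On $\mathcal D+v$, orthogonality gives $\sum_l|x_l+v_l|^2\geq k\e^2$. Then \eqref{quad} gives $\sum_lf(x_l+v_l)\leq-ck\e^2/2\leq-\eta$. This proves \eqref{push}.

\step{3}{Producing a critical group in degree $m_k+1$}
Apply Lemma~\ref{confine} with $\gamma=0$ on a ball so large that $F=S_k$ near all the cells $\mathcal D+sv$. Choose $\delta\in(0,\eta/2)$ so that $0$ is the only critical value of $F$ in $[-\delta,\delta]$. Choose a regular value $b>\eta$. The cell $\mathcal D$ defines a class in $H_{m_k}(F^0,F^{-\delta})$.

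We show that this class is nonzero. By \eqref{const}, the Hessian of $F$ at the origin is positive definite on a subspace $V^+$ of codimension $m_k$. It is nonpositive on the linear span $V^-$ of $\mathcal D$, so $V^+$ and $V^-$ are complementary. In a small neighborhood $U$ of the origin, $F^0$ meets $V^+$ only at $0$. Projection along $V^+$ is therefore a map of pairs
\[
\big(F^0\cap U,\ (F^0\cap U)\setminus\{0\}\big)\to\big(V^-,\ V^-\setminus\{0\}\big).
\]
It is the identity on $\mathcal D\cap U$. Hence the image of $[\mathcal D]$ in the critical group at the origin is nonzero.

By (M2), $[\mathcal D]$ remains nonzero in $H_{m_k}(F^\delta,F^{-\delta})$. By \eqref{push}, it vanishes in $H_{m_k}(F^b,F^{-\delta})$. The exact sequence of the triple gives $H_{m_k+1}(F^b,F^\delta)\neq0$. By (M1) and Lemma~\ref{confine}(i), this contradicts \eqref{none}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
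Suppose that for infinitely many primes $k$ there is almost surely no orbit of minimal period $k$. Proposition~\ref{select} gives one tame Hamiltonian with gaps that has no orbit of any of these minimal periods. This contradicts Theorem~\ref{conley}. So for every large prime such orbits occur with positive probability, and hence almost surely have positive density.
\end{proof}

\section{Appendix A: Classical tools}

\subsection*{The Local Lemma}
We use the following form of the Lov\'asz Local Lemma \cite{EL,ES}; see \cite[Lemma 5.1.1 and the remarks after it]{AS}. Let $(A_\alpha)$ be finitely many events, with weights $x_\alpha\in(0,1)$ and sets of neighbors $\mathcal N(\alpha)$. Suppose that
\begin{equation}\label{LLL}
\bP(A_\alpha\cap F)\leq\bP(F)\;x_\alpha\prod_{\alpha'\in\mathcal N(\alpha)}(1-x_{\alpha'})
\end{equation}
whenever $F$ is an intersection of complements of events $A_{\alpha'}$ with $\alpha'\notin\mathcal N(\alpha)\cup\{\alpha\}$. Then with positive probability none of the events occurs.

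\subsection*{Critical groups}
Homology has coefficients in $\bZ/2$. For a smooth function $F$ on a Euclidean space, write $F^c=\{F\leq c\}$. The \emph{critical groups} at an isolated critical point $w$ of value $c$ are $C_j=H_j(F^c,F^c\setminus\{w\})$. They depend only on the germ of $F-c$ at $w$. The following facts are in \cite{GM}, \cite[Chapter I]{Cha} and \cite[Chapter 8]{MW}. In (M1) and (M2), $F$ satisfies the Palais--Smale condition and has finitely many critical points below each level.
\begin{enumerate}[(M1)]
\item If $a<b$ are regular values and $H_j(F^b,F^a)\neq0$, then $C_j\neq0$ at some critical point with value in $(a,b)$.
\item If $(c,b]$ contains no critical value, then $F^c$ is a deformation retract of $F^b$.
\item At an isolated critical point of Morse index $i$ and nullity $\nu$, we have $C_j=0$ unless $i\leq j\leq i+\nu$. If $C_{i+\nu}\neq0$, then the \emph{reduced function} has a strict local maximum. The reduced function is the restriction of $F$ to the local $\nu$-dimensional manifold on which $\nabla F$ lies in the kernel of the Hessian at the critical point.
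\end{enumerate}

\section{Appendix B: Screened laws and the periodic case}

\noindent\textbf{(i)} (\emph{Periodic fields}) Let $\bP$ be the point mass at a $\bZ^n$-periodic Hamiltonian. It has range $\ell$ for every $\ell>0$. Periodic orbits in $\bR^n$ are the lifts of contractible periodic orbits on $\bT^{2d}$. If the $1$-periodic orbits are not isolated, there are infinitely many on the torus. Otherwise Theorem~\ref{B}(2) gives at least $2d+1$, which is the bound of \cite{CZ}, and Theorem~\ref{C} gives the Conley Conjecture for the torus \cite{Hi}.

\medskip\noindent\textbf{(ii)} (\emph{Finite range}) If $\bP$ has range $\ell$, take $r'=r+\ell$ and $\delta=\e$ in Definition~\ref{screened}. Examples are smooth stationary Gaussian Hamiltonians whose covariance has compact support in space, and sums of translates of a compactly supported Hamiltonian over a Poisson process. A periodic Hamiltonian may be added to either.

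\medskip
In the remaining examples
\[
H(t,x)=\sum_{a\in\bZ^n}K_{s_a}(t,x-a).
\]
Here $(s_a)$ is a stationary ergodic field with values in a compact metric space. The smooth functions $K_s$ depend continuously on $s$ and are supported in a fixed cube.

\medskip\noindent\textbf{(iii)} (\emph{Finitely many building blocks}) If the $s_a$ take finitely many values, so does the restriction of $H$ to any cube. A local event of sufficiently small probability is then null. Hence the law is screened, whatever the correlations of $(s_a)$. This includes aperiodic tilings of the lattice.

\medskip\noindent\textbf{(iv)} (\emph{Gibbsian fields}) Let the law of $(s_a)$ be an ergodic Gibbs measure for a translation invariant, absolutely summable interaction. The classical Heisenberg model at any positive temperature is an example. Given the spins outside a finite set, the spins inside have a density between $C^{-1}$ and $C$ with respect to a fixed product measure, where $C$ depends only on the set and the interaction. Hence $\bP(E\cap F)\leq C^2\,\bP(E)\bP(F)$ in Definition~\ref{screened} once $r'$ is large, and the law is screened.

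\end{document}
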